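\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\db}{\overline\partial}
\newcommand{\pd}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\RE}{\operatorname{Re}}

\title[Newlander--Nirenberg theorem and uniformization]{Global Newlander--Nirenberg theorem without boundary regularity and uniformization of almost complex hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

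\begin{document}

\begin{abstract}
Let $M$ be a complete simply connected K\"ahler manifold of dimension $n$ whose holomorphic sectional curvature lies within $\ve(n)$ of $-4$. We prove that $M$ is biholomorphic to a bounded domain in $\C^n$. The curvature is not required to converge at infinity. The same construction gives a scale-invariant global Newlander--Nirenberg theorem: a formally integrable almost complex structure on the open ball that is $C^1$ close to the standard one in the Bergman metric is induced by an embedding of the closed ball whose H\"older exponent is close to $1/2$. The proof glues local solutions by a slowly varying partition of unity to obtain a holomorphic vector field, and then linearizes that field globally.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\B$ be the unit ball of $\C^n$, $n\geq2$, and let $g_0$ be its invariant metric of holomorphic sectional curvature $-4$. We study complex manifolds that resemble $(\B,g_0)$ near each point, with an error that is small but need not decay at infinity. Our two main results are as follows.

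\begin{thm}\label{kahler}
Let $0<\eta<1$. There is $\ve=\ve(n,\eta)>0$ with the following property. Let $M$ be a complete simply connected K\"ahler manifold of dimension $n$ with holomorphic sectional curvature in $[-4-\ve,-4+\ve]$. Then $M$ is biholomorphic to a bounded domain in $\C^n$. More precisely, for each $p_0\in M$ there is an injective holomorphic map $F\colon M\to\C^n$ with
\[
F(p_0)=0,\qquad (1-\eta)\B\subset F(M)\subset(1+\eta)\B,
\]
and $F$ extends to a homeomorphism from the geodesic compactification of $M$ onto $\overline{F(M)}$.
\end{thm}

\begin{thm}\label{NN}
Let $0<s<1/2$ and $\eta>0$. There is $\ve=\ve(n,s,\eta)>0$ with the following property. Let $A$ be smooth on the open ball $\B$ and define a formally integrable almost complex structure. Assume that
\begin{equation}\label{smallA}
\sup_{\B}\,(|A|+|\nabla A|)<\ve,
\end{equation}
where the norms and the connection are those of $g_0$. Then there is an injective map $F\colon\overline\B\to\C^n$ with $\|F-\id\|_{\Lambda^s(\overline\B)}<\eta$ whose restriction to $\B$ is a diffeomorphism taking this structure to the standard one.
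\end{thm}

Here $\Lambda^s$ is the H\"older space and $A=\sum A_{\bar\alpha}^\beta\, d\bar z_\alpha\otimes\pd/\pd z_\beta$. The structure defined by $A$ has the $(0,1)$ vector fields $\pd/\pd\bar z_\alpha+\sum_\beta A^\beta_{\bar\alpha}\,\pd/\pd z_\beta$. It is \emph{formally integrable} if their span is closed under the Lie bracket.

A formally integrable structure has local holomorphic coordinates \cite{NN}. The global problem asks for one coordinate map on a whole domain. Hamilton \cite{Ha} solved it for small $C^\infty$ deformations, under conditions on the Levi form and on cohomology. Structures of finite smoothness on strongly pseudoconvex domains in $\C^n$ were treated by Gan--Gong \cite{GG} and by Shi \cite{Sh}, who needs $A$ to be small in $\Lambda^{r_0}$ for some $r_0>3/2$. Our starting point is the work of Gong--Shi \cite{GS} on $C^2$ domains in complex manifolds. They assume smallness in $\Lambda^{r_0}$ with $r_0>5/2$, and they show that $A\in\Lambda^r$ gives $F\in\Lambda^s$ for all $s<r+1/2$.

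These theorems require regularity of $A$ at the boundary. In one variable no such regularity is needed: the theorem of Ahlfors--Bers \cite{AB} uses only the invariant norm $\sup|A|$. Condition \eqref{smallA} is likewise invariant under all automorphisms of $\B$, and Theorem~\ref{NN} may be read as the case $r=0$ of the gain of almost half a derivative. The Euclidean coefficients of $A$ need not have boundary values, and some may be unbounded. One block of coefficients must tend to zero, however. For $A$ smooth on $\overline\B$, this says that the contact distribution of the sphere is unchanged.

Theorem~\ref{kahler} concerns a question of Greene--Wu \cite{GW} and Yau \cite{Ya}. Is a complete simply connected K\"ahler manifold of pinched negative curvature a bounded domain, and does it at least carry a nonconstant bounded holomorphic function? Bland \cite{Bl} constructed such functions under hypotheses that force the curvature to converge exponentially to that of $\B$. Pinoy \cite{Pi} constructed a CR boundary under exponential convergence. Wu--Yau \cite{WY} compared the given metric with the Bergman, Kobayashi and K\"ahler--Einstein metrics, and Bracci--Gaussier--Zimmer \cite{BGZ} studied pinched metrics on manifolds already known to be domains. To our knowledge, no pinching condition short of constant curvature was previously known to produce even one nonconstant bounded holomorphic function. Theorem~\ref{kahler} answers both questions when the pinching is close enough to that of $\B$. One cannot conclude that $M$ is the ball, since generic small perturbations of $\B$ are inequivalent to it \cite{BSW} and their Bergman metrics have almost constant holomorphic sectional curvature \cite{GK}.

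Both theorems follow from a statement that does not mention curvature. Let $B_R=\{\|z\|<\tanh R\}$ be the $g_0$-ball of radius $R$ about $0$.

\begin{defn}
Let $M$ be a simply connected complex manifold of dimension $n$ with a complete Riemannian metric $g$. We call $M$ an \emph{$\ve$-ball} if each $p\in M$ has a \emph{chart}, by which we mean an injective holomorphic map $\phi_p\colon B_{1/\ve}\to M$ with $\phi_p(0)=p$ and $(1-\ve)g_0\leq\phi_p^*g\leq(1+\ve)g_0$.
\end{defn}

\begin{thm}\label{main}
Let $0<\eta<1$ and $0<s<1/2$. There is $\ve>0$ such that for every $\ve$-ball $M$, every $p_0\in M$ and every chart $\phi$ at $p_0$, there is an injective holomorphic map $F\colon M\to\C^n$ with these properties.
\begin{enumerate}
\item[(a)] $F\circ\phi(z)=z+O(\|z\|^2)$, and $\|F\circ\phi-\id\|<\eta$ on $B_{1/\eta}$.
\item[(b)] $(1-\eta)\B\subset F(M)\subset(1+\eta)\B$.
\item[(c)] $|dF|\leq Ce^{-2s\dist(p_0,\cdot)}$, where $C$ depends only on $n$.
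\item[(d)] $M$ is Gromov hyperbolic, and $F$ extends to a homeomorphism from its Gromov compactification onto $\overline{F(M)}$.
\end{enumerate}
\end{thm}

Since $p_0$ is arbitrary, (a), (b) and the Schwarz lemma give the following.

\begin{cor}
For $\ve$ small, the Carath\'eodory and Kobayashi lengths of each tangent vector $V$ of an $\ve$-ball, or of a manifold as in Theorem~\ref{kahler}, lie between $(1-\eta)|V|$ and $(1+\eta)|V|$.
\end{cor}

The proofs in \cite{GG,Sh,GS} compose diffeomorphisms obtained from a homotopy formula. In our setting there is no boundary on which to build such a formula, and no initial map into $\C^n$. We construct instead the pull-back by $F$ of the Euler field $\sum z_j\pd/\pd z_j$.

Our $\ve$ comes from compactness arguments, and the construction depends on the star-shaped geometry of $\B$. This leaves two problems.

\begin{prob}
Find an explicit $\ve$ in Theorem~\ref{kahler}. Can it be independent of $n$?
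\end{prob}

\begin{prob}
Extend Theorem~\ref{NN} to all strongly pseudoconvex domains in $\C^n$.
\end{prob}

\section{Outline of the paper}

Section~\ref{s:pre} describes the model and constructs an approximate K\"ahler potential $\psi$ on $M$. It also constructs partitions of unity with supports of bounded size and with $\sum|d\chi_j|$ as small as we wish. This is the form of Yu's property A \cite{Yu} that is familiar for hyperbolic spaces. Such partitions are used to glue local inverses in the theory of limit operators; see \cite{SW}.

Section~\ref{s:loc} solves two problems on $B_R$, with main constants independent of $R$. The first is the $\db$-equation with a growing weight. The second is the equation
\begin{equation}\label{riccati}
Z\wedge\db Z=0,
\end{equation}
which says that the $(1,0)$ field $Z$ spans a holomorphic line field. The linear equation $\db Z=0$ is not suitable here, because its component along the Euler field has a weight that does not grow. Equation \eqref{riccati} discards that component.

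Section~\ref{s:glob} glues the local solutions. Each gluing halves the error and loses no derivatives, so no smoothing is needed. We obtain a holomorphic foliation of $M\setminus\{p_0\}$.

In Section~\ref{s:lin} we choose a holomorphic field $X$ tangent to this foliation, with controlled growth along the leaves, and solve $XF=F$. Then $F$ maps leaves into complex lines. Nehari's argument \cite{Ne} shows that $F$ is injective on each leaf, and Theorem~\ref{main} follows. Section~\ref{s:end} deduces Theorems~\ref{kahler} and~\ref{NN}.

\section{Preliminaries}\label{s:pre}

\subsection{Notation and the model}
We write $\|\cdot\|$ for Euclidean norms and $|\cdot|$ for norms given by a Hermitian metric. A $(1,0)$ vector $V$ and the real vector $V+\overline V$ have the same length. Positive constants $C,c$ depend only on $n$. Put $z\cdot\bar b=\sum z_j\bar b_j$ and $\delta(z)=1-\|z\|^2$. The metric $g_0$ is
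\[
|V|^2=\delta^{-1}\|V\|^2+\delta^{-2}|V\cdot\bar z|^2 ,
\]
and its sectional curvature lies in $[-4,-1]$. The involution $\tau_a$ of $\B$ exchanging $0$ and $a$ satisfies
\begin{equation}\label{mob}
\delta(\tau_az)=\delta(a)\delta(z)\,|1-z\cdot\bar a|^{-2}.
\end{equation}

For $b\in\overline\B$ define
\[
\psi_b=\log\frac{|1-z\cdot\bar b|^2}{\delta(z)},\qquad
Y_b=(1-z\cdot\bar b)\sum_j(z_j-b_j)\frac{\pd}{\pd z_j},\qquad E=Y_0 .
\]
The complex Hessian of $\psi_b$ is $g_0$. Up to a constant, $\psi_b$ is $2\log\cosh\dist(b,\cdot)$ if $\|b\|<1$, and it is twice the Busemann function of $b$ if $\|b\|=1$. For real $f$, let $\nabla'f$ be the $(1,0)$ field with $\langle V,\nabla'f\rangle=Vf$ for all $(1,0)$ vectors $V$. The inverse of $g_0$ is $\delta\,(\delta_{jk}-z_j\bar z_k)$, which gives
\begin{equation}\label{gradient}
\nabla'e^{\psi_b}=Y_b .
\end{equation}

We will use the classical sup-norm estimate on a ball \cite{HL}:
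\begin{enumerate}
\item[(H)] Every smooth bounded $\db$-closed $(0,q)$ form $f$ on $B_R$, $q\geq1$, equals $\db v$ for a smooth $v$ with $\sup|v|\leq C_R\sup|f|$.
\end{enumerate}

\subsection{Sequences of $\ve$-balls}
Consider a sequence of $\ve_\nu$-balls with $\ve_\nu\to0$, each with a base point and a chosen chart at every point. It suffices to prove that the conclusions of Theorem~\ref{main} hold for large $\nu$. We fix such a sequence until the end of Section~\ref{s:lin}, omit $\nu$ from the notation, and always take $\nu$ large.

The symbol $o(1)$ denotes a quantity that tends to zero as $\nu\to\infty$, uniformly on $M$. To verify such a bound, it is enough to take an arbitrary sequence of points $q\in M$ and check it at $q$ along a subsequence. The chart at $p_0$ is called the \emph{central chart}. When we speak of $B_R$ as a subset of $M$, we use this chart.

\begin{lemma}\label{metric}
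We may replace $g$ by a Hermitian metric, within a factor $1+o(1)$ of it, such that $g=g_0$ on $B_3$ and $\phi_q^*g\to g_0$ in $C^\infty_{loc}(\B)$ for every sequence $q$.
\end{lemma}

\begin{proof}
Let $\{x_i\}$ be a maximal $1$-separated set. Let $\chi\geq0$ equal $1$ on $B_2$ and have compact support in $B_3$. Put $\chi_i=\chi\circ\phi_{x_i}^{-1}$ and
\[
\tilde g=\sum\chi_i\,(\phi_{x_i})_*g_0\Big/\sum\chi_i .
\]
The image of $\phi_q$ contains any metric ball of fixed radius about $q$. By a volume count, boundedly many terms occur on such a ball. The transition maps $\phi_{x_i}^{-1}\circ\phi_q$ are holomorphic and almost isometric, so they subconverge smoothly to isometries of $g_0$. Thus $\phi_q^*\tilde g\to g_0$ smoothly. Finally, interpolate between $g_0$ and $\tilde g$ by a fixed cut-off on $B_4\setminus B_3$.
\end{proof}

Now $M$ is a Cartan--Hadamard manifold with sectional curvature in $[-5,-1/4]$. The change of metric does not affect (d). It does not affect (c) either, since $s<1/2$ is arbitrary. Put $r=\dist(p_0,\cdot)$.

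\begin{lemma}\label{potential}
There is $\psi\in C^\infty(M)$ with $\psi=\psi_0$ on $B_2$ and $|\psi-2r|\leq C$ such that every sequence $q$ has a subsequence along which
\[
\psi\circ\phi_q-\psi(q)\to\psi_b\quad\text{in }C^\infty_{loc}(\B)
\]
for some $b\in\overline\B$ with $\|b\|=\lim\tanh r(q)$.
\end{lemma}

\begin{proof}
We first obtain locally uniform convergence for $\varrho=2\log\cosh r$ in place of $\psi$. If $r(q)$ is bounded, take $b=\lim\phi_q^{-1}(p_0)$. Suppose that $r(q)\to\infty$. The functions $r-r(q)$ are convex, have unit gradient, and have bounded Hessian on each fixed ball about $q$. They subconverge in $C^1_{loc}$ to a convex function on $(\B,g_0)$ with unit gradient. Such a function is a Busemann function \cite[Lemma 3.4]{BGS}. Hence $\varrho-\varrho(q)\to\psi_b$ with $\|b\|=1$.

Fix a nonzero $k\geq0$ in $C_0^\infty((1,2))$. Let $\tilde\varrho(x)$ be the average of $\varrho$ with respect to $k(\dist(x,y))\,dV(y)$. In the charts, these kernels converge smoothly to the kernel of the model. The function $\psi_b\circ\tau_a-\psi_0$ is pluriharmonic, so the average of $\psi_b$ in the model is $\psi_b+c_0$, with $c_0$ independent of $b$. Thus $\tilde\varrho-c_0$ converges smoothly as required. To obtain $\psi$, interpolate between this function and $\psi_0$ on $B_3\setminus B_2$.
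\end{proof}

The complex Hessian of $\psi$ is $(1+o(1))g$. In particular, $M$ is Stein.

\subsection{Slowly varying partitions of unity}

\begin{lemma}\label{partition}
There is $C_0=C_0(n)$ such that for all $L\geq1$ and $T\geq4$ there is a smooth locally finite partition of unity $\{\chi_j\}_{j\geq0}$ on $M$ with
\[
\sum_j|d\chi_j|\leq C_0/L .
\]
Moreover, $\chi_0=1$ on $\{r\leq T\}$ and $\supp\chi_0\subset\{r<T+L+4\}$. For $j\geq1$, the support of $\chi_j$ lies within distance $L+2$ of a point $p_j$ with $r(p_j)\geq T$.
\end{lemma}

\begin{proof}
Start with a partition of unity subordinate to the balls of radius $2$ about a maximal $1$-separated set, with the sum of the gradient norms at most $C$. Let $\chi_0^0$ be the sum of the members whose centers satisfy $r<T+2$. Call the other members $\chi_j^0$ and their centers $p_j$. Let $\pi_t(x)$ be the point of the segment $[p_0,x]$ at distance $\max(r(x)-t,0)$ from $p_0$, and put
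\[
\chi_j=\frac1L\int_0^L\chi_j^0\circ\pi_t\,dt .
\]
These functions are smooth, because each $\chi_j^0$ is constant near $p_0$. The assertions about supports are immediate.

In the radial direction we have $\pd_r\chi_j=L^{-1}(\chi_j^0-\chi_j^0\circ\pi_L)$, so $\sum|\pd_r\chi_j|\leq2/L$. If $v\perp\pd_r$, Rauch's comparison theorem gives $|d\pi_t(v)|\leq e^{-t/2}|v|$. Hence $\sum|d\chi_j(v)|\leq 2C|v|/L$.
\end{proof}

\section{Local estimates}\label{s:loc}

\subsection{The scalar equation}
Weighted estimates of the following type on the ball are well known; see \cite{Ch,Be}. We give a proof, because the independence of $R$ is essential.

\begin{lemma}\label{scalar}
Let $\kappa>0$, $b\in\overline\B$ and $R\geq3$. If $v\in C^\infty(B_R)$ and $|\db v|\leq e^{\kappa\psi_b}$, there is a holomorphic function $h$ on $B_{R-2}$ with $|v-h|\leq C_\kappa e^{\kappa\psi_b}$. The constant depends only on $n$ and $\kappa$.
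\end{lemma}

\begin{proof}
Dividing by $(1-z\cdot\bar b)^{2\kappa}$, we may assume $b=0$. Let $\lambda=\tanh(R-1)$ and $\tilde v(z)=v(\lambda z)$. Then $\tilde v$ is bounded on $\B$, and the Schwarz lemma gives $|\db\tilde v|\leq\delta^{-\kappa}$.

Let $\mu$ be the probability measure proportional to $\delta^{2\kappa}$ times Lebesgue measure. Let $u$ be $\tilde v$ minus its orthogonal projection onto the holomorphic functions in $L^2(\mu)$. Fix $a\in\B$ and put
\[
u_a(\zeta)=(1-\zeta\cdot\bar a)^{-n-1-2\kappa}\,u(\tau_a\zeta).
\]
The map $u\mapsto u_a$ is a multiple of a unitary operator of $L^2(\mu)$ that maps the holomorphic subspace onto itself. Therefore $\int u_a\,d\mu=0$. By \eqref{mob},
\[
|\db u_a|(\zeta)\leq\delta(a)^{-\kappa}\delta(\zeta)^{-\kappa}|1-\zeta\cdot\bar a|^{-n-1}.
\]

Let $m(t)$ be the mean of $u_a(t\omega)$ over unit vectors $\omega$. By rotation invariance, $m'(t)$ is twice the mean of $\sum\bar\omega_j(\pd u_a/\pd\bar\zeta_j)(t\omega)$. The vector $\omega$ has length $(1-t^2)^{-1}$ at $t\omega$. The mean of $|1-t\omega\cdot\bar a|^{-n-1}$ is at most $C(1-t^2)^{-1}$ by \cite[Prop.~1.4.10]{Ru}. Hence
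\[
|m'(t)|\leq C\delta(a)^{-\kappa}(1-t^2)^{-\kappa-2}.
\]
Also $\mu\{\|\zeta\|>t\}\leq C_\kappa(1-t^2)^{2\kappa+1}$. Since $m(0)=u(a)$ and $\int u_a\,d\mu=0$,
\[
|u(a)|=\Bigl|\int_0^1m'(t)\,\mu\{\|\zeta\|>t\}\,dt\Bigr|
\leq C_\kappa\delta(a)^{-\kappa}\int_0^1(1-t^2)^{\kappa-1}dt .
\]
The last integral is finite. Take $h(z)=v(z)-u(z/\lambda)$, and note that $\delta(z/\lambda)\geq c\,\delta(z)$ on $B_{R-2}$.
\end{proof}

\subsection{The equation for line fields}
For a $(1,0)$ field $Z$, the expression $Z\wedge\db Z$ is a $(0,1)$ form with values in bivectors. It is multiplied by $f^2$ when $Z$ is multiplied by a function $f$. Put $N_R(V)=\sup_{B_R}(|V|+|\db V|)$. We call $Z$ \emph{normalized} if it is holomorphic on $B_1$, the field $Z-E$ vanishes to second order at $0$, and $Z\wedge\db Z=0$ on $B_2$.

\begin{lemma}\label{line}
There is $C_1=C_1(n)$, and for each $R\geq6$ there are $\theta_R,K_R>0$, such that the following holds. Let $b=0$ or $\|b\|=1$. Let $Z$ be a smooth field on $B_R$, normalized if $b=0$, with
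\[
N_R(Z-Y_b)\leq\theta_R,\qquad |Z\wedge\db Z|\leq\sigma e^{2\psi_b},\qquad\sigma\leq\theta_R .
\]
Then there is a smooth field $V$ on $B_{R-3}$ with
\[
(Z+V)\wedge\db(Z+V)=0,\quad N_{R-3}(V)\leq K_R\sigma,\quad |Z\wedge V|\leq C_1\sigma e^{2\psi_b}.
\]
If $b=0$, then $Z+V$ is normalized.
\end{lemma}

\begin{proof}
Write $\theta=\theta_R$. In this proof the constants in $O(\cdot)$ may depend on $R$, while $C$ does not. By taking $\theta$ small, we make every term $O(\theta\sigma)$ at most $\sigma e^{2\psi_b}$.

\smallskip
\emph{Case $\|b\|=1$.} We may assume $b=(0,\dots,0,1)$. Use the coordinates $w=(1+z_n)/(1-z_n)$ and $\zeta_j=z_j/(1-z_n)$ for $j<n$. Then
\[
e^{-\psi_b}=\rho:=\RE w-\|\zeta\|^2,\qquad g_0=\frac{\|d\zeta\|^2}{\rho}+\frac{|\pd\rho|^2}{\rho^2},\qquad Y_b=-2\pd_w .
\]
Write $Z=a\,(\pd_w+v\cdot\pd_\zeta)$. Then $a+2$, $\db a$ and $v$ are $O(\theta)$. For $v'\in\C^{n-1}$,
\begin{equation}\label{wedge}
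|(\pd_w+v\cdot\pd_\zeta)\wedge(v'\cdot\pd_\zeta)|=\bigl(\tfrac12+O(\theta)\bigr)\rho^{-3/2}\|v'\| .
\end{equation}
The hypothesis therefore gives $|\db v|\leq C\sigma e^{\psi_b/2}$. Lemma~\ref{scalar} with $\kappa=1/2$ gives a holomorphic $h$ with $\|h-v\|\leq C\sigma e^{\psi_b/2}$. Put $V=a\,(h-v)\cdot\pd_\zeta$. Then $Z+V$ is $a$ times a holomorphic field, and $V$ and $\db V$ are $O(\sigma)$. The last estimate follows from \eqref{wedge}.

\smallskip
\emph{Case $b=0$.} We regard vector fields as $\C^n$-valued functions. The analogue of \eqref{wedge} is
\begin{equation}\label{wedge0}
|E\wedge V|=\delta^{-3/2}\|z\wedge V\|.
\end{equation}

We first multiply $Z$ by a function to make it almost holomorphic. Write
\[
\db Z=\alpha\otimes Z+\beta,\qquad \sum\bar z_j\beta^j=0,
\]
with $\alpha=0$ and $\beta=0$ on $B_1$. Then $\alpha=O(\theta)$ and $\beta=O(\sigma)$, and $\beta=0$ on $B_2$. Applying $\db$ and taking the product with $\bar z$, we get
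\[
(Z\cdot\bar z)\,\db\alpha=\sum d\bar z_j\wedge\beta^j .
\]
So $\db\alpha=O(\sigma)$, and $\db\alpha=0$ on $B_2$. By (H) there is $\alpha'=O(\sigma)$ with $\db\alpha'=\db\alpha$. On $B_2$ we have $\alpha'=\db a'$ with $a'=O(\sigma)$. Subtracting $\db(\chi a')$ for a fixed cut-off $\chi$, we arrange that $\alpha'=0$ on $B_1$.

By (H) again, $\alpha-\alpha'=\db a$ with $a=O(\theta)$ and $a(0)=0$. The function $a$ is holomorphic on $B_1$. The field $\hat Z=e^{-a}Z$ is normalized, and
\[
\db\hat Z=\alpha'\otimes\hat Z+e^{-a}\beta=O(\sigma),\qquad
E\wedge\db\hat Z=e^{-2a}Z\wedge\db Z+O(\theta\sigma).
\]
Solve $\db W=\db\hat Z$ with $W=O(\sigma)$. Since $W$ is holomorphic on $B_1$, we may subtract its $1$-jet at $0$ and assume that it vanishes there to second order.

It remains to correct $W$ by a holomorphic field so that the constant becomes independent of $R$. By \eqref{wedge0}, the coefficients of $\db(z\wedge W)$ have norm at most $C\sigma\delta^{-1/2}$. Lemma~\ref{scalar} gives a holomorphic bivector field $U=O(\sigma)$ on $B_{R-2}$ with
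\begin{equation}\label{U}
\|U-z\wedge W\|\leq C\sigma\delta^{-1/2}.
\end{equation}
By Cauchy's estimates on $B_1$, the $2$-jet of $U$ at $0$ has size at most $C\sigma$. We subtract it, which preserves \eqref{U}.

The holomorphic trivector field $G=z\wedge U=z\wedge(U-z\wedge W)$ satisfies $\|G\|\leq C\sigma\delta^{-1/2}$. So its first Euclidean derivatives are at most $C\sigma\delta^{-3/2}$ on $B_{R-3}$. Let $\dv=\sum_j\iota(dz_j)\,\pd/\pd z_j$, where $\iota$ denotes contraction. Then
\[
\dv G+z\wedge\dv U=(E+n-2)U,
\]
where $E$ acts on the coefficients of $U$. Integrating along rays gives
\[
U-z\wedge H=\int_0^1t^{n-3}(\dv G)(tz)\,dt,\qquad H(z):=\int_0^1t^{n-2}(\dv U)(tz)\,dt .
\]
If $n=2$, then $G=0$. If $n\geq3$, the first integral is at most $C\sigma\delta^{-1/2}$. With \eqref{U} we obtain $\|z\wedge(H-W)\|\leq C\sigma\delta^{-1/2}$ on $B_{R-3}$. Moreover $H=O(\sigma)$ is holomorphic and vanishes to second order at $0$.

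Put $V=e^a(H-W)$. Then $Z+V$ is $e^a$ times the holomorphic field $\hat Z-W+H$, and it is normalized. Both $V$ and $\db V$ are $O(\sigma)$. Finally $Z\wedge V=E\wedge(H-W)+O(\theta\sigma)$, and \eqref{wedge0} gives the last estimate.
\end{proof}

\section{Globalizing the local solutions}\label{s:glob}

\subsection{The linear problem}

\begin{prop}\label{linear}
Let $\Phi$ be a smooth real function on $M$ whose complex Hessian is $(1+o(1))g$. If $v\in C^\infty(M)$ and $|\db v|\leq e^\Phi$, there is a holomorphic function $h$ on $M$ with $h(p_0)=v(p_0)$ and $|v-h|\leq Ce^\Phi$.
\end{prop}

\begin{proof}
Take the partition of Lemma~\ref{partition} with $T=4$, and put $R=L+12$. In the chart at $p_j$, the closed form $i\pd\db(\Phi-\psi_0)$ is $o(1)$ on $B_R$. By the Poincar\'e lemma and (H), it has a real potential that is $o(1)$. Thus $\Phi=\psi_0+\RE G_j+o(1)$ on $B_R$, with $G_j$ holomorphic.

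Apply Lemma~\ref{scalar} with $\kappa=1$ to $e^{-G_j}v$. We get a holomorphic $h_j$ near $\supp\chi_j$ with $|v-h_j|\leq Ce^\Phi$, where $C$ is independent of $L$. Adding a constant multiple of $e^{G_0}$ to $h_0$, we may also assume $h_0(p_0)=v(p_0)$. This preserves the estimate, since $\psi_0\geq0$. The function $v'=\sum\chi_jh_j$ then satisfies
\[
v'(p_0)=v(p_0),\qquad |v'-v|\leq Ce^\Phi,\qquad
|\db v'|=\Bigl|\sum(h_j-v)\,\db\chi_j\Bigr|\leq\frac{CC_0}{L}e^\Phi .
\]
Fix $L\geq2CC_0$ and iterate. The iterates converge locally uniformly to the required $h$.
\end{proof}

\subsection{The nonlinear problem}

\begin{prop}\label{foliation}
There are a smooth $(1,0)$ field $Z$ on $M$, vanishing only at $p_0$, and a smooth $\db$-closed $(0,1)$ form $\alpha$ such that:
\begin{enumerate}
\item[(i)] $\db Z=\alpha\otimes Z$;
\item[(ii)] on $B_{1/2}$ we have $\alpha=0$ and $\|Z-E\|\leq o(1)\|z\|^2$;
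\item[(iii)] for $q$ and $b$ as in Lemma~\ref{potential}, $e^{-\psi(q)}\phi_q^*Z\to Y_b$ and $\phi_q^*\alpha\to0$ in $C^\infty_{loc}(\B)$.
\end{enumerate}
\end{prop}

\begin{proof}
For fields on $M$ put
\[
N(V)=\sup e^{-\psi}(|V|+|\db V|),\qquad\sigma(Z)=\sup e^{-2\psi}|Z\wedge\db Z| .
\]
Let $Y=\nabla'e^\psi$. It equals $E$ on $B_2$, so it is normalized. By \eqref{gradient} and Lemma~\ref{potential}, $e^{-\psi(q)}\phi_q^*Y\to Y_b$ smoothly. Since $Y_b$ is holomorphic, $\sigma(Y)=o(1)$.

\smallskip
\emph{Choice of constants.} The number $L$ will be fixed below and depends only on $n$. Let $R=L+6$. By Lemma~\ref{potential} and the continuity of $(\psi_b,Y_b)$ in $b$, there is $T\geq4$, independent of $\nu$, such that each $q$ with $r(q)\geq T$ admits a unit vector $b$ with
\[
N_R\bigl(e^{-\psi(q)}\phi_q^*Y-Y_b\bigr)\leq\theta_R/2,\qquad
|\psi\circ\phi_q-\psi(q)-\psi_b|\leq1\ \text{ on }B_R .
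\]
Put $R_0=T+L+8$. For large $\nu$ the same inequalities hold with $q=p_0$, $b=0$, and $R_0$ in place of $R$. Take the partition of Lemma~\ref{partition} for $L$ and $T$.

\smallskip
\emph{The inductive step.} We claim that there are $\theta_*,K>0$, independent of $\nu$, with the following property. If $Z$ is smooth and normalized, $N(Z-Y)\leq\theta_*$ and $\sigma:=\sigma(Z)\leq\theta_*$, then there is a smooth normalized $Z'$ with
\begin{equation}\label{step}
N(Z'-Z)\leq K\sigma,\qquad\sigma(Z')\leq\sigma/2 .
\end{equation}
For small $\theta_*$, Lemma~\ref{line} applies to $e^{-\psi(p_j)}Z$ in the chart at $p_j$. We use the radius $R$ for $j\geq1$ and the radius $R_0$ for $j=0$. This gives fields $V_j$ near $\supp\chi_j$ such that $Z_j=Z+V_j$ satisfies
\[
Z_j\wedge\db Z_j=0,\qquad|V_j|+|\db V_j|\leq K'\sigma e^\psi,\qquad|Z\wedge V_j|\leq C_2\sigma e^{2\psi}.
\]
Here $K'$ depends on $L$ and $T$, but $C_2$ depends only on $n$.

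Put $Z'=\sum\chi_jZ_j=Z+\sum\chi_jV_j$. It is normalized, and the first estimate in \eqref{step} holds. Using $\sum\chi_j=1$ and $Z_j\wedge\db Z_j=0$, we find
\[
Z'\wedge\db Z'=\sum_j\db\chi_j\otimes(Z'\wedge V_j)-\frac12\sum_{j,k}\chi_j\chi_k\,(V_j-V_k)\wedge\db(V_j-V_k).
\]
Write $Z'\wedge V_j=Z\wedge V_j+(Z'-Z)\wedge V_j$. It follows that
\[
\sigma(Z')\leq C_0C_2L^{-1}\sigma+K''\sigma^2,
\]
with $K''$ independent of $\nu$. Take $L\geq4C_0C_2$, and then $\theta_*\leq1/(4K'')$. This proves \eqref{step}.

\smallskip
\emph{Convergence.} Start the iteration with $Y$. Since $\sigma(Y)=o(1)$, it continues indefinitely, and all iterates satisfy $N(Z-Y)\leq2K\sigma(Y)$. The iterates converge locally uniformly to a continuous field $Z_\infty$ with $|Z_\infty-Y|\leq o(1)e^\psi$. This field is holomorphic on $B_1$ and has the $1$-jet of $E$ at $0$. By the Schwarz lemma, $\|Z_\infty-E\|\leq o(1)\|z\|^2$ on $B_1$. Hence $Z_\infty$ vanishes only at $p_0$.

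Away from $p_0$, the line field $\ell=\C Z_\infty$ is holomorphic. Indeed, divide the components of an iterate, in local coordinates, by a component whose limit is nonzero. Since $\sigma\to0$, the $\db$ of these quotients tends to zero uniformly.

Let $P_\ell$ be the orthogonal projection onto $\ell$. Let $\chi$ equal $1$ on $B_{1/2}$ and have compact support in $B_1$, and put
\[
Z=\chi Z_\infty+(1-\chi)P_\ell Y .
\]
This field is smooth and spans $\ell$, which gives (i) and (ii). Applying $\db$ to (i) gives $\db\alpha=0$. In the charts, $\ell$ converges to $\C Y_b$ locally uniformly away from $b$. These line fields are holomorphic, so the convergence is smooth. The same holds for the convergence $Z_\infty\to E$ on $B_1$. This proves (iii).
\end{proof}

\section{The linearizing map and proof of Theorem~\ref{main}}\label{s:lin}

\subsection{Continuation along the leaves}
Consider the real field $\xi=e^{-\psi}(Z+\overline Z)$. On $B_{1/2}$ we have $\xi\psi=2\RE(Z\cdot\bar z)\geq\|z\|^2$. By Proposition~\ref{foliation}(iii), $\xi\psi=2\tanh^2r+o(1)$ on $M$. So $p_0$ is the only critical point of the exhaustion $\psi$, and
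\begin{equation}\label{xi}
\xi\psi\geq c\min(1,\psi),\qquad\psi>0\ \text{ on }M\setminus\{p_0\}.
\end{equation}
Put $\xi_1=\xi/(\xi\psi)$ on $M\setminus\{p_0\}$. We call its integral curves \emph{flow lines}. Each flow line lies in a leaf of $\ell$, is parametrized by $t=\psi\in(0,\infty)$, and tends to $p_0$ as $t\to0$.

\begin{lemma}\label{continue}
Let $X=e^uZ$ be holomorphic, with $u$ smooth and $u(p_0)=0$. There is a holomorphic map $F\colon M\to\C^n$ with $XF=F$ and $F(z)=z+O(\|z\|^2)$ at $p_0$. Moreover, for each holomorphic function $k$ on $M$ with $k(p_0)=0$, there is a holomorphic function $h$ on $M$ with $Xh=k$ and $h(p_0)=0$.
\end{lemma}

\begin{proof}
The linear part of $X$ at $p_0$ is $E$. Poincar\'e's linearization theorem therefore gives $F$ near $p_0$. In the coordinates $F$ we have $X=E$, and we take $h(z)=\int_0^1k(tz)\,dt/t$.

We use Zerner's theorem \cite[Thm.~9.4.7]{Ho}. It says that a holomorphic solution of a linear equation, defined on one side of a noncharacteristic real $C^1$ hypersurface, extends across it when the coefficients and the right side are holomorphic there. By \eqref{xi}, $X\psi\neq0$ off $p_0$. So the compact hypersurfaces $\{\psi=t\}$, $t>0$, are noncharacteristic for $X$. The set of $t>0$ for which $F$ and $h$ extend to $\{\psi<t\}$ is thus nonempty, open and closed.
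\end{proof}

\begin{prop}\label{field}
There is a holomorphic field $X=e^uZ$ with $u(p_0)=0$ and
\[
\db u=-\alpha,\qquad|Zu|\leq o(1)e^\psi,\qquad|u|\leq o(1)(1+\psi).
\]
\end{prop}

\begin{proof}
Since $M$ is Stein, there is a smooth $u_0$ with $\db u_0=-\alpha$ and $u_0(p_0)=0$. The field $X_0=e^{u_0}Z$ is holomorphic. We have no bound for $u_0$, but $\pd\db u_0=-\pd\alpha=o(1)$. Hence $\Phi=\psi+\RE u_0$ is a weight as in Proposition~\ref{linear}, and
\[
|\db(X_0u_0)|\leq C|X_0|\,|\pd\db u_0|\leq o(1)e^\Phi .
\]
That proposition gives a holomorphic $k$ with $k(p_0)=0$ and $|X_0u_0-k|\leq o(1)e^\Phi$. Solve $X_0h=k$ by Lemma~\ref{continue}, and put $u=u_0-h$. Then $Zu=e^{-u_0}(X_0u_0-k)$, which gives $|Zu|\leq o(1)e^\psi$.

On $B_{1/2}$, the function $Zu$ is holomorphic and vanishes at $0$. The Schwarz lemma and $\db u=-\alpha$ therefore give $|\xi u|\leq o(1)\min(1,\psi^{1/2})$ on $M$. By \eqref{xi}, $|\xi_1u|\leq o(1)\max(1,\psi^{-1/2})$. Integration along flow lines gives the last estimate.
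\end{proof}

From now on, $X$ is this field and $F$ is given by Lemma~\ref{continue}.

\subsection{Proof of (a), (b) and (c)}
On each fixed $B_R\subset M$ we have $X\to E$, and so $\|X-E\|\leq o(1)\|z\|^2$. Let $z(t)$ solve $\dot z=-X(z)$ with $z(0)\in B_R$. Then $\|z(t)\|\leq e^{-3t/4}\|z(0)\|$ and $F(z(t))=e^{-t}F(z(0))$. Hence
\[
F(z(0))=\lim_{t\to\infty}e^tz(t)=z(0)-\int_0^\infty e^t(X-E)(z(t))\,dt=z(0)+o(1).
\]
This proves (a). By a degree argument it also proves the first inclusion in (b).

Along flow lines,
\begin{equation}\label{ode}
\xi_1F=\frac{e^{-\psi-u}}{\xi\psi}\,F .
\end{equation}
By Proposition~\ref{field}, $|e^{\pm u}|\leq2e^{\psi/4}$. So the coefficient in \eqref{ode} has modulus at most $Ce^{-3\psi/4}$ on $\{\psi\geq1\}$. For fixed $t\geq1$ we have $\|F\|\leq1+o(1)$ on $\{\psi\leq t\}$, and thus
\[
\sup_M\|F\|\leq(1+o(1))\exp(Ce^{-3t/4}).
\]
Choosing $t$ large completes the proof of (b). Equation \eqref{ode} also shows that $F\neq0$ off $p_0$ and that $\|F\|\geq c$ on $\{\psi\geq1\}$.

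We turn to (c). The map $ZF=e^{-u}F$ is bounded by $Ce^{\psi/4}$ and satisfies $\db(ZF)=\alpha\,ZF$. Interior elliptic estimates in the charts give the same bound for its differential. Therefore
\begin{equation}\label{dxi}
\|\xi_1F\|+|d(\xi_1F)|\leq Ce^{-3\psi/4}\qquad\text{on }\{\psi\geq1\}.
\end{equation}
On this set, $\xi_1$ converges in the charts to $\grad\psi_b/|\grad\psi_b|^2$. In the model we have $|\grad\psi_b|\leq2$, and $\nabla^2\psi_b(v,v)\geq2|v|^2$ for $v$ tangent to a level set. It follows that $\langle\nabla_v\xi_1,v\rangle\geq s|v|^2$ for real $v$ with $d\psi(v)=0$, when $\nu$ is large.

Let $v(t)$ be such a vector, transported by the flow of $\xi_1$, which permutes the level sets. Then $|v(\tau)|\leq e^{-s(t-\tau)}|v(t)|$ for $1\leq\tau\leq t$. The derivative of $dF(v(t))$ is $d(\xi_1F)(v(t))$, so
\[
\|dF(v(t))\|\leq C|v(1)|+C\int_1^te^{-3\tau/4}|v(\tau)|\,d\tau\leq Ce^{-st}|v(t)| .
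\]
The remaining direction $\xi_1$ is covered by \eqref{dxi}, and the set $\{\psi\leq1\}$ is covered by Cauchy's estimates. Since $|\psi-2r|\leq C$, this proves (c).

\subsection{Injectivity}
Let $\mathcal L\subset\C^n$ be a complex line through $0$, and let $S=F^{-1}(\mathcal L)$. Because $XF=F$, the map $F$ changes only by scalar factors along a leaf of $\ell$. Near $p_0$, the set $S$ is a disc, and every point of $S\setminus\{p_0\}$ is joined to the punctured disc by a flow line. So $S\setminus\{p_0\}$ is a single leaf. It meets a local transversal of the foliation in a countable analytic set, which must be discrete. Hence $S$ is a closed connected smooth complex curve, and it is complete in the induced metric.

Identify $\mathcal L$ isometrically with $\C$ and put $f=F|_S$. Then $df\neq0$ on $S$. It suffices to show that $f$ is injective.

\begin{lemma}\label{schwarzian}
For every line $\mathcal L$ and every unit speed geodesic $\gamma$ of $S$, the Schwarzian derivative of $f\circ\gamma$ is $-2+o(1)$, uniformly.
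\end{lemma}

\begin{proof}
A complex line through $0$ meets $\B$ in a disc with the metric $|d\zeta|/(1-|\zeta|^2)$. Its unit speed geodesics are M\"obius images of $t\mapsto\tanh t$, which has Schwarzian derivative $-2$. We compare with this model along a sequence of points $q=\gamma(0)$.

Suppose first that $r(q)$ is bounded. In the central chart, $F\to\id$ smoothly. So in the coordinate $f$, the metric of $S$ converges smoothly to that of the disc. The geodesics subconverge smoothly, and the claim follows.

Now suppose that $r(q)\to\infty$, and use the chart at $q$. The piece of $S$ through $0$ converges smoothly to a piece of the line $z=\zeta b$, where $\|b\|=1$. We use $\zeta=z\cdot\bar b$ as a coordinate on it. Put $\lambda=e^{u(q)+\psi(q)}$. By Proposition~\ref{field}, $|\lambda|\to\infty$, and $u-u(q)\to0$ on this piece of $S$. Hence $\lambda^{-1}X$ converges there to $Y_b=-(1-\zeta)^2\pd_\zeta$. The function $\tilde f=\lambda(f/f(q)-1)$ satisfies
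\[
(\lambda^{-1}X)\tilde f=1+\lambda^{-1}\tilde f,\qquad\tilde f(q)=0 .
\]
So $\tilde f$ converges to the M\"obius function $-\zeta/(1-\zeta)$. The metrics and the geodesics again subconverge smoothly. Since $f\circ\gamma$ and $\tilde f\circ\gamma$ have the same Schwarzian derivative, the claim follows.
\end{proof}

Let $a\in\C$ and put $y=(f\circ\gamma-a)\,((f\circ\gamma)')^{-1/2}$. The function $y$ satisfies $y''=-\frac12\mathcal Sy$, where $\mathcal S$ is the Schwarzian derivative of $f\circ\gamma$. By Lemma~\ref{schwarzian}, $(|y|^2)''=2|y'|^2+(2+o(1))|y|^2\geq0$. Thus
\begin{equation}\label{convex}
|f-a|^2/|df|\quad\text{is convex along the geodesics of }S,
\end{equation}
where $|df|$ is the operator norm. Suppose that $f$ takes the value $a$ at two distinct points. By \eqref{convex}, $f=a$ along a geodesic joining them. This contradicts $df\neq0$. Hence $F$ is injective, and so it is biholomorphic onto an open set.

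\subsection{Proof of (d)}
The manifold $M$ is Gromov hyperbolic. Along a geodesic segment $I$, the function $r$ therefore grows at unit rate away from its minimum, up to an additive constant. So $\int_Ie^{-2sr}\leq C_se^{-2s\dist(p_0,I)}$. By (c), $F$ extends continuously to the compactification. Since $F$ is a homeomorphism from $M$ onto an open set, it maps no ideal point into $F(M)$. It remains to show that ideal points $e,e'$ with $F(e)=F(e')$ coincide.

On $\{\psi\geq1\}$ the flow lines are uniform quasi-geodesics. Take a limit of flow lines through points tending to $e$. By the Morse lemma, we get a flow line $x(t)$ that tends to $e$. In the same way we get a flow line $x'(t)$ that tends to $e'$. Since $F(e)\neq0$, both lie in $S=F^{-1}(\C F(e))$.

Let $a\in\C$ correspond to $F(e)$. By \eqref{dxi}, $|f-a|\leq Ce^{-3t/4}$ at $x(t)$ and at $x'(t)$. On $S$ we have $|df|\geq ce^{-5\psi/4}$. This follows from $|df|=|f|/|X|$ where $\psi\geq1$, and from $F\to\id$ where $\psi\leq1$. Each point of $S$ is the center of a conformal disc of uniform size, and $a\notin f(S)$. So Koebe's theorem gives $|f-a|\geq c|df|$.

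Let $\gamma_t$ be a minimizing geodesic of $S$ from $x(t)$ to $x'(t)$. By \eqref{convex} and these estimates,
\[
ce^{-5\psi/4}\leq|f-a|^2/|df|\leq Ce^{-t/4}\qquad\text{on }\gamma_t .
\]
Thus $\psi\geq t/5-C$ on $\gamma_t$. The length of $\gamma_t$ is at most $Ct$, as one sees by following the two flow lines back to $p_0$. Since the curvature is at most $-1/4$, the angle between $x(t)$ and $x'(t)$ at $p_0$ is at most $Cte^{-ct}$. Hence $e=e'$. This completes the proof of Theorem~\ref{main}.\qed

\section{Proof of Theorems~\ref{kahler} and~\ref{NN}}\label{s:end}

It remains to produce charts. We use the following standard interior form of the Newlander--Nirenberg theorem.

\begin{lemma}\label{interior}
Let $J_\nu$ be smooth formally integrable almost complex structures on $\overline{B_{R+1}}$ that converge in $C^1$ to the standard structure $J_0$. For large $\nu$ there are $J_\nu$-holomorphic maps $f_\nu\colon B_R\to\C^n$ with $f_\nu(0)=0$ that converge to the identity in $C^1(B_R)$.
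\end{lemma}

\begin{proof}
By \cite{NN}, $(B_{R+1},J_\nu)$ is a complex manifold. All operators below refer to $J_\nu$. The forms $i\pd\db\|z\|^2$ converge uniformly to the Euclidean form. So they are K\"ahler forms, and the manifolds are Stein.

Let $\Theta$ be the $(n,0)$ part of $dz_1\wedge\dots\wedge dz_n$. Then $\db\Theta=\gamma\wedge\Theta$, where $\gamma\to0$ uniformly. Put $z_0=1$. We apply the $L^2$ estimate for $(n,1)$ forms with the weight $\|z\|^2$ \cite{De}, which involves no curvature of the metric. It gives functions $e_j\to0$ in $L^2$ such that $(z_j+e_j)\Theta$ is holomorphic for $0\leq j\leq n$.

Now $\db e_j+e_j\gamma\to0$ uniformly. Interior $L^p$ estimates for this elliptic system give $e_j\to0$ locally uniformly. The functions $(z_j+e_j)/(1+e_0)$ are holomorphic and converge locally uniformly to $z_j$. By the Schauder estimates, they converge in $C^1(B_R)$. Subtract their values at $0$.
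\end{proof}

\begin{proof}[Proof of Theorem~\ref{kahler}]
By Theorem~\ref{main}, it suffices to show that for each $\ve'>0$, the manifold $M$ is an $\ve'$-ball when $\ve$ is small. Consider pointed manifolds $(M_\nu,g_\nu,J_\nu,q_\nu)$ as in the theorem, with $\ve_\nu\to0$.

A K\"ahler curvature tensor is determined by its holomorphic sectional curvature through polarization. So the curvature tensor of $g_\nu$ is within $C\ve_\nu$ of the model tensor. In particular $M_\nu$ is a Cartan--Hadamard manifold of bounded curvature. By the Cheeger--Gromov compactness theorem \cite[Ch.~11]{Pe}, a subsequence converges in the pointed $C^{1,1/2}$ topology.

The Jacobi equation, written in parallel frames, shows that $g_\nu$ converges locally uniformly to $g_0$ in unitary normal coordinates at $q_\nu$. So the limit is isometric to $(\B,g_0)$, and the isometry is of class $C^2$ by \cite{CH}. For every $R$ we thus obtain smooth embeddings of $\overline{B_{R+1}}$ into $M_\nu$, sending $0$ to $q_\nu$, under which $g_\nu\to g_0$ in $C^1$.

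Since $J_\nu$ is parallel, it subconverges in $C^1$ to a parallel complex structure for $g_0$. The holonomy group of $g_0$ is $U(n)$, so this limit is $\pm J_0$. Composing with complex conjugation if necessary, we may assume that it is $J_0$. Take $R>1/\ve'$. Composing the embeddings with the maps $f_\nu^{-1}$ of Lemma~\ref{interior} gives the required chart at $q_\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{NN}]
Let $A_\nu$ satisfy \eqref{smallA} with $\ve_\nu\to0$. For every $p\in\B$, the pull-back $\tau_p^*A_\nu$ satisfies the same bound. By Lemma~\ref{interior}, the ball with the metric $g_0$ and the structure $A_\nu$ is an $\ve_\nu'$-ball with $\ve'_\nu\to0$. The chart at $0$ can be chosen to converge to the identity.

Fix $s'\in(s,1/2)$. Theorem~\ref{main} gives coordinate maps $F_\nu$ that converge locally uniformly to the identity. By (d), they extend injectively to $\overline\B$. We have $e^{-2\dist(0,\cdot)}\leq\delta$, and a Euclidean unit vector has $g_0$-length at most $1/\delta$. So by (c), the Euclidean gradient of $F_\nu$ is at most $C\delta^{s'-1}$. By the Hardy--Littlewood lemma, the maps $F_\nu$ are bounded in $\Lambda^{s'}(\overline\B)$. This space embeds compactly in $\Lambda^s(\overline\B)$, and hence $\|F_\nu-\id\|_{\Lambda^s(\overline\B)}\to0$.
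\end{proof}

\end{document}
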